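\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\1}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tp}{\tilde\phi}
\newcommand{\vr}{\varrho}
\newcommand{\oM}{\overline M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quantized singularities for the $H$-system]{Quantized finite-time singularities for the heat flow of the $H$-system: construction and classification}
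\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sire, Wei, Zheng and Zhou constructed a solution of $u_t=\Delta u-2u_{x_1}\wedge u_{x_2}$, $u:\R^2\times[0,T)\to\R^3$, that concentrates one $H$-bubble at a scale of order $(T-t)/|\log(T-t)|^2$. We show that bubbles can concentrate at any finite set of points, each with its own prescribed orientation and its own prescribed scale
\[
\kappa\,(T-t)^L\,|\log(T-t)|^{-\frac{2L}{2L-1}},\qquad \kappa>0,\quad L=1,2,3,\dots
\]
Conversely, every corotational solution that blows up in finite time with bounded Dirichlet energy forms exactly one bubble, and does so at one of these rates. The energy bound cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Conformal parametrizations of surfaces of mean curvature one in $\R^3$ solve the $H$-system $\Delta u=2u_{x_1}\wedge u_{x_2}$; see \cite{St} for the classical theory. Its entire solutions of finite energy, the $H$-bubbles, were classified by Brezis and Coron \cite{BC}. Up to symmetries, the bubble of least energy is
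\[
W(x)=\frac1{1+|x|^2}\begin{bmatrix}2x\\ |x|^2-1\end{bmatrix},\qquad \int_{\R^2}|\nabla W|^2=8\pi .
\]
We write $\omega=W-W(\infty)$. Chanillo and Malchiodi \cite{CM} proved that $W$ is non-degenerate. The same holds for the equivariant bubbles of higher degree \cite{SWZZ}, but not for all bubbles \cite{GLZ}.

This paper concerns the negative gradient flow of $E_H[u]=\frac12\int|\nabla u|^2+\frac23\int u\cdot(u_{x_1}\wedge u_{x_2})$, namely
\begin{equation}\label{flow}
u_t=\Delta u-2u_{x_1}\wedge u_{x_2}\quad\text{in }\R^2\times(0,T),\qquad u(\cdot,0)=u_0 .
\end{equation}
A solution is always smooth, with $\nabla u$ bounded on $\R^2\times[0,t]$ for each $t<T$. It blows up at time $T$ if $\nabla u$ is unbounded on $\R^2\times[0,T)$. Existence and regularity were studied in \cite{Re,CL,BDS}. Huang, Tan and Wang \cite{HTW} gave conditions on the data that force blow-up in a bounded domain. Sire, Wei, Zheng and Zhou \cite{SWZZ} constructed a solution that concentrates one copy of $W$, at one point, at a scale of order $(T-t)/|\log(T-t)|^2$. To our knowledge, no other blow-up rate has been obtained for \eqref{flow}.

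More is known for two related equations: the harmonic map heat flow into $\mathbb S^2$, and the critical heat equation in $\R^4$. The rates
\begin{equation}\label{rates}
\la_{L,\kappa}(t)=\kappa\,\frac{(T-t)^L}{|\log(T-t)|^{2L/(2L-1)}},\qquad \kappa>0,\quad L=1,2,\dots,
\end{equation}
were predicted formally in \cite{BHK,FHV}. Rapha\"el and Schweyer \cite{RS1,RS2} realized all of them for the corotational harmonic map flow; see \cite{Sc} for the heat equation. D\'avila, del Pino and Wei \cite{DDW} obtained the rate $L=1$ at finitely many points without symmetry. In the converse direction, finite-time blow-up of the harmonic map flow does not occur in the higher equivariance classes \cite{KM,JK}. In the corotational class, T.~Kim \cite{Ki} showed that exactly one bubble forms, and he lists the determination of its scale as an open problem.

Our first result realizes every finite configuration of the rates \eqref{rates} for \eqref{flow}. A map is called \emph{corotational} if $u=(f(r,t)e^{i\theta},g(r,t))$ with $f$ and $g$ real.

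\begin{theorem}[Blow-up with prescribed points, rates and orientations]\label{A}
Let $q_1,\dots,q_N\in\R^2$ be distinct, let $L_j\ge1$ be integers, $\kappa_j>0$ and $Q_j\in SO(3)$. For every sufficiently small $T>0$ there are $u_0\in C_c^\infty(\R^2;\R^3)$ and $u_*\in H^1\cap W^{1,\infty}(\R^2;\R^3)$ such that the solution of \eqref{flow} exists on $[0,T)$, blows up exactly at the points $q_j$, and
\[
u(x,t)-u_*(x)-\sum_{j=1}^N Q_j\,\omega\Big(\frac{x-q_j}{\la_{L_j,\kappa_j}(t)}\Big)\longrightarrow0\quad\text{in }L^\infty\cap\dot H^1(\R^2)\text{ as }t\to T .
\]
In particular $|\nabla u|^2dx\overset{*}{\rightharpoonup}|\nabla u_*|^2dx+8\pi\sum_j\delta_{q_j}$. If $N=1$, $q_1=0$ and $Q_1=I$, then $u$ can be taken corotational.
\end{theorem}

Our second result says that in the corotational class the list \eqref{rates} is complete. No closeness to a bubble is assumed.

\begin{theorem}[Classification]\label{B}
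Let $u$ be a corotational solution of \eqref{flow} that blows up at a time $T<\infty$, and assume
\begin{equation}\label{bdd}
\sup_{t<T}\|\nabla u(t)\|_{L^2(\R^2)}<\infty .
\end{equation}
Then $u(t)$ converges locally smoothly in $\R^2\setminus\{0\}$ to a map $u_*$. There are an integer $L\ge1$, a constant $\kappa>0$ and $Q=\operatorname{diag}(\pm1,\pm1,1)\in SO(3)$ such that
\[
\sup_{0<|x|\le1}|x|\,\Big|\nabla\Big(u(x,t)-u_*(x)-Q\,\omega\Big(\frac x{\la_{L,\kappa}(t)}\Big)\Big)\Big|\longrightarrow0\quad\text{as }t\to T .
\]
Moreover $f(\cdot,t)$ changes sign for $t$ close to $T$.
\end{theorem}

\begin{cor}\label{C}
Let $u_0\in C_c^\infty$ be corotational, with $f(\cdot,0)\ge0$ and $E_H[u_0]<0$. Such data exist. The solution blows up in finite time, and its Dirichlet energy is unbounded. Hence \eqref{bdd} cannot be removed from Theorem \ref{B}.
\end{cor}

\begin{remark}\
\begin{itemize}
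\item The case $N=1$, $L_1=1$ of Theorem \ref{A} contains the blow-up theorem of \cite{SWZZ}. That theorem is not used here.
\item Theorem \ref{B} is proved through the radial system \eqref{4d} in $\R^4$. With $k\equiv0$, the same proof classifies the finite-time blow-up rates of $\dot H^1$-bounded radial solutions of $\phi_t=\Delta\phi+2\phi^3$ in $\R^4$.
\item We do not prove a classification without symmetry, and we do not describe the singularities of Corollary \ref{C}.
\end{itemize}
\end{remark}

\noindent{\bf A roadmap to the proofs.}
Theorem \ref{A} is proved by the inner--outer gluing method \cite{CDM,DDW}, with a non-local correction modelled on those of \cite{DDW,SWZZ}. Higher rates come from making the outer solution vanish to high order, as in \cite{Ha,DMWZZ}. Three choices keep the argument short.
\begin{itemize}
\item Scale and orientation are merged into one parameter, a conformal $3\times2$ matrix. The two non-local systems of \cite{SWZZ} then become a single one.
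\item A small damping term is added to the inner problem and returned to the outer one. An energy estimate then suffices for the inner problem.
\item The slowly decaying error is split at an intermediate scale. This gives a Volterra equation of the second kind, which is inverted with no loss of derivatives.
\end{itemize}

For Theorem \ref{B} we use that $\phi=f/r$ solves a \emph{linear} equation $\phi_t=\Delta\phi+V\phi$ in $\R^4$. We first obtain a bubble decomposition, as \cite{JL} does for the harmonic map flow. We exclude a second bubble by looking at the two innermost scales, as in \cite{Ki}. As in \cite{KM}, the remainder is controlled by the energy dissipation. The main step is to localize this control, and to deduce that $V\phi$ is negligible at the parabolic scale \emph{relative to $\phi$ itself}. So $\phi$ either vanishes to infinite order at $(0,T)$ or is asymptotic to a caloric polynomial. The zero number excludes the first case; see \cite{Mi} for its use in classifying supercritical rates. In the second case, the degree of the polynomial determines $L$, and the drift of its coefficient produces the logarithm.

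Section \ref{s2} collects notation. Sections \ref{s3}--\ref{s7} prove Theorem \ref{A}. Sections \ref{s8} and \ref{s9} prove Theorem \ref{B} and Corollary \ref{C}. Four technical lemmas are proved in the appendix.

\section{Notations and preliminaries}\label{s2}

Throughout, $\tau=T-t$ and $s=|\log\tau|$. In integrals over $t'$, a prime means evaluation at $t'$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$ and $A:E=\operatorname{tr}(A^{\mathsf T}E)$. We fix a smooth radial cut-off $\eta$, equal to $1$ on $B_1$ and supported in $B_2$. Put
\[
\cN(u,v)=-u_{x_1}\wedge v_{x_2}-v_{x_1}\wedge u_{x_2},\qquad L_U=\Delta+2\cN(U,\cdot),
\]
so that \eqref{flow} reads $u_t=\Delta u+\cN(u,u)$.

Let $\iota:\R^2\to\R^3$ be the inclusion, and consider the four-dimensional cone $\mathcal C=\{\la Q\iota:\la>0,\ Q\in SO(3)\}\subset\R^{3\times2}$. A matrix $P\in\mathcal C$ determines $\la$ and $Q$. Set
\[
U=U_{P,\xi}=Q\,\omega\Big(\frac{x-\xi}\la\Big)=\frac{2P(x-\xi)-2\la^2Qe_3}{\la^2+|x-\xi|^2}.
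\]
For $E\in T_P\mathcal C$ and $b\in\R^2$, let $Z_{E,b}$ be the derivative of $U_{P,\xi}$ in the direction $(E,b)$. Then $L_UZ_{E,b}=0$, and
\begin{equation}\label{Z}
|\nabla U|\les\frac\la{(\la+|x-\xi|)^2},\qquad
\Big|Z_{E,b}-\frac{2E(x-\xi)}{\la^2+|x-\xi|^2}\Big|\les\frac{(|E|+|b|)\la}{(\la+|x-\xi|)^2},
\end{equation}
with the corresponding bounds for derivatives. Let $\mathcal Z$ be the six-dimensional space of all $Z_{E,b}$ at $(P,\xi)=(\iota,0)$.

\begin{lemma}\label{ident}
For $A\in\R^{3\times2}$,
\[
\int 2\cN(U,Ax)\cdot Z_{E,b}=4\pi A:E,\qquad \int Z_{0,b}\cdot Z_{0,b'}=4\pi\, b\cdot b',\qquad \int Z_{P,0}\cdot Z_{0,b}=0 .
\]
\end{lemma}

\begin{lemma}\label{spec}
The operator $L_W$ is self-adjoint on $L^2(\R^2;\R^3)$. It has a smooth, exponentially decaying eigenfunction $Y$, $\|Y\|_2=1$, with eigenvalue $e_0>0$. Let $\mathcal Q(\varphi)=-\int L_W\varphi\cdot\varphi$. For every $\varphi\in H^1$ with $\int\varphi\cdot Y=0$ there is $Z\in\mathcal Z$ with $\|\nabla(\varphi-Z)\|_2^2\les\mathcal Q(\varphi)$.
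\end{lemma}

Let $\Gamma$ be the heat kernel of $\R^{\mathsf n}$, extended by zero to negative times. Let $K_m(x,t;z,t')$ be $\Gamma(x-z,t-t')$ minus its Taylor polynomial in $(x,t)$ at $(0,T)$ of parabolic degree at most $m$. This polynomial is caloric. Write $d=(\tau+|x|^2)^{1/2}$ and $D=(\tau'+|z|^2)^{1/2}$.

\begin{lemma}\label{kernel}
For $i\in\{0,1\}$ with $i\le m$,
\begin{equation}\label{K}
|\nabla_x^iK_m|\les
\begin{cases}
d^{m+1-i}D^{-\mathsf n-m-1},&D\ge4d,\\
|\nabla^i\Gamma(x-z,t-t')|+d^{m-i}D^{-\mathsf n-m},&D\le4d.
\end{cases}
\end{equation}
Let $0<\gamma<1$.
\begin{enumerate}
\item[(i)] If $\mathsf n=2$, $m\ge1$ and $|F|\le D^{m-1}|z|^{\gamma-1}$, then $|\nabla\iint K_mF|\les d^{m-1+\gamma}$.
\item[(ii)] If $\mathsf n=4$ and $|F|\le D^{m+\gamma+1/2}|z|^{-5/2}$, then $|\iint K_mF|\les d^{m+\gamma}(d/|x|)^{1/2}$.
\end{enumerate}
\end{lemma}

\section{Approximation and improvement}\label{s3}

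In Sections \ref{s3}--\ref{s7}, $T$ is small, and constants depend on the data of Theorem \ref{A} but not on $T$. Fix $r_0\le1/4$ such that the balls $B_{4r_0}(q_j)$ are disjoint. We work at one point at a time and usually drop the index $j$. We write $r=|x-q|$, $d=(\tau+r^2)^{1/2}$ and $\zeta=\eta((x-q)/r_0)$. The prescribed rotation is denoted by $Q_0$, and $P_0=Q_0\iota$. Put
\[
\nu=\frac1{2L-1},\quad \mu=\kappa L\tau^{L-1}s^{-1-\nu},\quad \la_*=\int_t^T\mu\,dt',\quad \rho=\tau^{-1/20},\quad R=\rho^4,\quad \delta=\la_*\rho .
\]
Then $\la_*=\la_{L,\kappa}(1+O(1/s))$ and $\la_*R\le\tau^{4/5}$.

\subsection{The parameters}
Let $\mathcal T=T_{P_0}\mathcal C$, and let $\Pi$ be the orthogonal projection onto $\mathcal T$. Near the ray $\R_+P_0\subset\mathcal T$, the cone is parametrized by a smooth map $\mathcal G$, homogeneous of degree one, with $\Pi\mathcal G(X)=X$, $\mathcal G(P_0)=P_0$ and $D\mathcal G(P_0)=\mathrm{id}$. The unknown parameters are measurable functions $p:[-T,T)\to\mathcal T$ and $b:[0,T)\to\R^2$ with
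\begin{equation}\label{pb}
|p|\le\mu s^{-1/2},\qquad |b|\le\mu .
\end{equation}
They define $X=\la_*P_0-\int_t^Tp$, $P=\mathcal G(X)=\la Q\iota$ and $\xi=q-\int_t^Tb$. Thus $\Pi\dot P=-\mu P_0+p$, and
\begin{equation}\label{par}
\Big|\frac\la{\la_*}-1\Big|+|Q-Q_0|+|D\mathcal G(X)-\mathrm{id}|+\frac{|\dot P+\mu P_0|}\mu\les s^{-1/2},\qquad |\xi-q|\le\la_*,\qquad |\dot Q|\les\frac1\tau .
\end{equation}

\subsection{The non-local correction}
The error $U_t=Z_{\dot P,b}$ of $U=U_{P,\xi}$ decays only like $1/r$. To remove its tail we use
\[
\Theta(x,a)=\frac x{|x|^2}\big(1-e^{-|x|^2/4a}\big).
\]
It satisfies $\partial_a\Theta=\Delta\Theta$, $\nabla\Theta(0,a)=I/(4a)$ and $|\nabla^i\Theta|\les a^{-(1+i)/2}$. Let $\Theta_{t'}$ be the Taylor polynomial of $(x,t)\mapsto\Theta(x-q,t-t'+\delta'^2)$ at $(q,T)$, of parabolic degree at most $2L-1$. Define
\[
\Phi^{(0)}(x,t)=-2\int_{-T}^T\dot P(t')\Big[\1_{t'<t}\,\Theta(x-q,t-t'+\delta'^2)-\Theta_{t'}(x,t)\Big]dt' .
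\]
The integral converges because $\int_{-T}^T\mu\tau^{-L}dt\les|\log T|^{-\nu}$. We have $\Phi^{(0)}(q,t)=0$ and
\begin{equation}\label{Phi0}
(\Delta-\partial_t)\Phi^{(0)}=2(1-\chi)\dot P\,\frac{x-q}{r^2},\qquad \chi:=e^{-r^2/4\delta^2}.
\end{equation}
For $0\le t<T$ introduce the operators
\[
\mathcal V[p](t)=2\log\rho\;p(t)+\int_{t-\tau}^t\frac{p(t')\,dt'}{t-t'+\delta(t)^2},\qquad
\cB[p](t)=\mathcal V[p](t)-\tau^{L-1}\int_t^T\frac{p(t')}{\tau'^L}dt' .
\]
Since $2\log\rho+\log(\tau/\delta^2)=\log(\tau/\la_*^2)=(2L-1)s+O(\log s)$, a Lipschitz function $p$ satisfies
\begin{equation}\label{Vlip}
\mathcal V[p]=(2L-1)s\,p+O\Big(\log s\sup_{[t-\tau,t]}(|p|+\tau|\dot p|)\Big).
\end{equation}
Also $\tau^{L-1}\int_t^T\mu'\tau'^{-L}dt'=(2L-1)s\mu$. This cancellation selects the exponent in \eqref{rates}. It gives the first of the two bounds
\begin{equation}\label{Bmu}
\cB[\mu]=O(\mu\log s),\qquad \cB[p]=O(\mu s^{1/2})\quad\text{if }|p|\les\mu s^{-1/2};
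\end{equation}
the second follows from the definition of $\cB$.

\begin{lemma}\label{corr}
For $d\le1$ we have $|\nabla\Phi^{(0)}|\les|\log T|^{-\nu}d^{2L-2}$. For $r\le\la_*R$ we have $|\nabla^2\Phi^{(0)}|\les\mu/\delta$. Finally,
\[
\nabla\Phi^{(0)}(q,t)=\log\rho\;\dot P-\tfrac12\cB[\dot P]+O(\mu).
\]
\end{lemma}

\begin{proof}
Let $\mathsf k$ be the gradient of the bracket in the definition of $\Phi^{(0)}$. For $i=0,1$, Taylor's formula gives
\[
|\nabla^i\mathsf k|\les\begin{cases}d^{2L-1-i}\tau'^{-L-1/2},&\tau'\ge4d^2,\\ \1_{t'<t}(t-t'+\delta'^2)^{-1-i/2}+d^{2L-2-i}\tau'^{-L},&\tau'\le4d^2.\end{cases}
\]
Integrate against $\mu(t')$. For $i=0$, the singular term contributes $O(\mu s)$ on $\tau'\le2\tau$, and is bounded by $C\tau'^{-1}\le C d^{2L-2}\tau'^{-L}$ on $2\tau\le\tau'\le4d^2$. This gives the first bound. For $i=1$ and $r\le\la_*R$ we get $O(\mu/\delta+\tau^{L-3/2})=O(\mu/\delta)$.

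At $x=q$,
\[
4\mathsf k=\Big(\frac{\1_{t'<t}}{t-t'+\delta'^2}-\sum_{i=0}^{L-1}\frac{\tau^i}{(\tau'+\delta'^2)^{i+1}}\Big)I .
\]
For $\tau'\ge2\tau$ this is $O(\tau^L\tau'^{-L-1})$, which contributes $O(\mu)$. For $\tau'\le2\tau$, the terms with $i\le L-2$ contribute $O(\mu)$. The term $i=L-1$ gives $\tau^{L-1}\int_t^T\dot P\tau'^{-L}dt'+O(\mu)$. Replacing $\delta'$ by $\delta(t)$ in the first term costs $O(\mu)$.
\end{proof}

\section{Formulating the gluing system}\label{s4}

Let $\eta_R=\eta((x-q)/(\la_*R))$, and let $\1$ be the indicator function of $\{r\le\la_*R\}$. We look for
\begin{equation}\label{ansatz}
u=\sum_j\big(\zeta U+\eta_R\varphi\big)_j+v,\qquad v=\sum_j\big(\zeta\Phi^{(0)}\big)_j+\Psi,\qquad \varphi=Q\,\Phi\Big(\frac{x-\xi}\la,t\Big).
\end{equation}
Put $\tilde v=v+\sum_j(\eta_R\varphi)_j$ and
\[
H=\1\,\big(2\cN(U,v)-\chi U_t\big),\qquad h(y,t)=\la^2Q^{-1}H(\xi+\la y,t).
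\]
By \eqref{Phi0}, $u$ solves \eqref{flow} if
\begin{align}
\la^2\Phi_t&=L_W\Phi-R^{-2}\Phi+h\quad\text{in }\R^2\times(0,T),\text{ for each }j,\label{inner}\\
\Psi_t&=\Delta\Psi+F,\qquad F=\cN(\tilde v,\tilde v)+\sum_j(F^1+F^2+F^3)_j,\label{outer}
\end{align}
where
\begin{align*}
F^1&=\Delta(\zeta U)+\cN(\zeta U,\zeta U)+[\Delta,\zeta]\Phi^{(0)},\\
F^2&=\zeta(1-\chi)\Big(2\dot P\frac{x-q}{r^2}-U_t\Big)+(1-\1)\big(2\cN(\zeta U,v)-\zeta\chi U_t\big),\\
F^3&=[L_U,\eta_R]\varphi+(\la R)^{-2}\eta_R\varphi-\varphi\,\partial_t\eta_R-\eta_R(\varphi_t-Q\Phi_t).
\end{align*}
Let $\bar L=\max_jL_j$, $\gamma=1/(40(\bar L+1))$ and $\varepsilon^2=|\log T|^{-1/(2\bar L-1)}$. Define the weights
\[
w=\prod_j\min(1,d_j)^{2L_j-2},\qquad \mathbf d=\min(1,d_1,\dots,d_N),\qquad \mathbf r=\min(1,|x-q_1|,\dots,|x-q_N|).
\]
We require that $\Psi$ and $\nabla\Psi$ be continuous on $\R^2\times[0,T)$, with
\begin{equation}\label{Psi}
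|\Psi|\le1,\qquad |\nabla\Psi|\le\varepsilon w\,\mathbf d^\gamma .
\end{equation}
Then $|\nabla v|\les\varepsilon w$ by Lemma \ref{corr}. Together with \eqref{Z} and \eqref{par} this gives
\begin{equation}\label{h}
|h|\les\alpha\langle y\rangle^{-2}\1_{|y|\le3R},\qquad \alpha:=\la_*\tau^{L-1}\rho .
\end{equation}

\section{Leading dynamics for the parameters}\label{s5}

Define $\cH_1(t)\in\mathcal T$ and $\cH_2(t)\in\R^2$ by
\[
\cH_1:E=\int H\cdot Z_{D\mathcal G(X)E,0}\quad(E\in\mathcal T),\qquad \cH_2\cdot b'=\int H\cdot Z_{0,b'}\quad(b'\in\R^2).
\]
Thus $h$ is orthogonal to $\mathcal Z$ exactly when $\cH_1=0$ and $\cH_2=0$.

\begin{lemma}\label{proj}
Under \eqref{pb} and \eqref{Psi}, $\cH_1=-2\pi\cB[p]+O(\mu\log s)$ and $\cH_2=-4\pi b+O(\mu s^{-1/2})$.
\end{lemma}

\begin{proof}
Let $A=\nabla\Phi^{(0)}(q,t)$, so that $|A|\les\mu s$. Let $E\in T_P\mathcal C$ and $b'\in\R^2$ be bounded. On the support of $H$, Lemma \ref{corr} and \eqref{Psi} give $|\nabla v-A|\les\mu r/\delta+\tau^{L-1+\gamma/2}$. Also $|\nabla U||Z_{E,b'}|\les\la_*(\la_*+r)^{-3}$. By Lemma \ref{ident},
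\[
\int\1\,2\cN(U,v)\cdot Z_{E,b'}=4\pi A:E+O(\mu/s).
\]
Next, \eqref{Z} gives
\[
\int\1\chi\,U_t\cdot Z_{E,0}=4\pi\dot P:E\int_{\la_*}^{\la_*R}e^{-r^2/4\delta^2}\frac{dr}r+O(\mu)=4\pi\log\rho\;\dot P:E+O(\mu).
\]
Hence $\int H\cdot Z_{E,0}=-2\pi\cB[\dot P]:E+O(\mu)$ by Lemma \ref{corr}. By \eqref{par} and \eqref{Bmu}, $\cB[\dot P]=O(\mu s^{1/2})$. So replacing $D\mathcal G(X)$ by the identity costs $O(\mu)$. Since $\Pi\cB[\dot P]=\cB[p]-\cB[\mu]P_0$, the first claim follows.

For the second claim, note that $\dot P+\mu P/\la\in T_P\mathcal C$ is $O(\mu s^{-1/2})$. Removing the factor $\1\chi$ from $\int\1\chi\,U_t\cdot Z_{0,b'}$ costs $O(\mu/s)$. By Lemma \ref{ident}, this integral therefore equals $4\pi b\cdot b'+O(\mu s^{-1/2})$.
\end{proof}

\section{Linear theories}\label{s6}

\subsection{The outer problem}

\begin{prop}\label{lout}
There is a linear map $F\mapsto\Psi$ with the following property. If $|F|\le w\,\mathbf r^{\gamma-1}$, then $\Psi_t=\Delta\Psi+F$, $\Psi(\cdot,0)\in C_c^\infty$, $|\Psi|\les1$ and $|\nabla\Psi|\les w\,\mathbf d^\gamma$. Moreover $\Psi$ and $\nabla\Psi$ are uniformly H\"older continuous.
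\end{prop}

\begin{proof}
Let $\Psi^1=\int_0^t\int\Gamma F$. The weight is uniformly locally in $L^p_x$ for some $p>2$, so $\Psi^1$ and $\nabla\Psi^1$ are bounded and H\"older continuous. Let $\mathsf t_j$ be the integral of $F$, over $\R^2\times(0,T)$, against the Taylor polynomial of $\Gamma$ at $(q_j,T)$ of degree $2L_j-1$. It is a caloric polynomial with bounded coefficients. Lemma \ref{kernel}(i) gives $|\nabla(\Psi^1-\mathsf t_j)|\les d_j^{2L_j-2+\gamma}$ near $q_j$. Here the part of $F$ away from $q_j$ contributes $O(d_j^{2L_j-1})$, by \eqref{K}.

For polynomials $\mathsf p_j$ of degree at most $2L_j-1$, let $\Psi^2=e^{t\Delta}\sum_j\zeta_j\mathsf p_j$. The map sending $(\mathsf p_j)$ to the Taylor polynomials of $\Psi^2(\cdot,T)$ at the points $q_j$ tends to the identity as $T\to0$. So there is a unique, bounded choice for which these polynomials equal $\mathsf t_j(\cdot,T)$. A caloric polynomial is determined by its values at $t=T$. Hence $\nabla(\Psi^2-\mathsf t_j)=O(d_j^{2L_j-1})$, and we take $\Psi=\Psi^1-\Psi^2$.
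\end{proof}

\subsection{The inner problem}

\begin{prop}\label{lin}
Let $h$ satisfy \eqref{h} and be orthogonal to $\mathcal Z$ at each time. Then \eqref{inner} has a unique solution $\Phi\in L^\infty(0,T;L^2)$ with $\Phi(\cdot,0)\in\R Y$, and
\begin{equation}\label{Phi}
|\Phi|+\langle y\rangle|\nabla\Phi|\les\alpha R^{3/2}\langle y\rangle^{-1}\qquad\text{for }|y|\le5R .
\end{equation}
\end{prop}

\begin{proof}
Write $\Phi=c(t)Y+\Phi^\perp$ with $\Phi^\perp\perp Y$. Then $\la^2\dot c=(e_0-R^{-2})c+\int h\cdot Y$. This equation has exactly one bounded solution, obtained by integrating from $T$. It satisfies $|c|\les\alpha$, because $\alpha$ is decreasing.

The function $\Phi^\perp$ solves \eqref{inner} with zero data and source $h-(\int h\cdot Y)Y$. Put $\mathsf N^2=\mathcal Q(\Phi^\perp)+R^{-2}\|\Phi^\perp\|_2^2$. Take $Z$ from Lemma \ref{spec} and let $\psi=\Phi^\perp-Z$, so that $\|\nabla\psi\|_2\les\mathsf N$. The space $\mathcal Z$ contains no non-zero constant. So Poincar\'e's inequality on $B_1$ gives $|Z|\les R\mathsf N\langle y\rangle^{-1}$. Hence the mean of $\psi$ on $B_{3R}$ is $O(\mathsf N)$, and the Sobolev--Poincar\'e inequality gives $\|\psi\|_{L^4(B_{3R})}\les R^{1/2}\mathsf N$. Since $\|h\|_{4/3}\les\alpha$,
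\[
\frac{\la^2}2\frac d{dt}\|\Phi^\perp\|_2^2+\mathsf N^2=\int h\cdot\psi\les\alpha R^{1/2}\mathsf N .
\]
Therefore $\la^2\frac d{dt}\|\Phi^\perp\|_2^2+R^{-2}\|\Phi^\perp\|_2^2\les\alpha^2R$. As $\la^2R^2\ll\tau$, a multiple of $\alpha^2R^3$ is a supersolution. So $\|\Phi^\perp\|_2\les\alpha R^{3/2}$.

Now use the time variable $\int\la^{-2}dt$, and apply interior estimates on backward cylinders of radius comparable to $\langle y\rangle$. They bound $|\Phi^\perp|+\langle y\rangle|\nabla\Phi^\perp|$ by $C(\langle y\rangle^{-1}\alpha R^{3/2}+\alpha)$. This proves \eqref{Phi}.
\end{proof}

\subsection{The non-local operator}

\begin{prop}\label{lnl}
There is a linear operator $\mathcal S$ with $\cB\mathcal S=\mathrm{id}$ such that $|f|\le\mu s^{1/2}$ on $[0,T)$ implies $|\mathcal Sf|\les\mu s^{-1/2}$ on $[-T,T)$. It is weak-$*$ continuous on bounded sets.
\end{prop}

\begin{proof}
\emph{Step 1.} We recall a classical fact \cite{GLS}. Let $k>0$ be smooth, decreasing and strictly log-convex on $[0,\infty)$. Its resolvent $\mathsf r$, defined by $\mathsf r+k*\mathsf r=k$, satisfies $\mathsf r>0$ and $\int\mathsf r\le1$. Indeed, at a first zero $t$ of $\mathsf r$ we would have
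\[
\mathsf r'(t)=\int_0^t\Big[\frac{k'}k(t)-\frac{k'}k(t-\sigma)\Big]k(t-\sigma)\mathsf r(\sigma)\,d\sigma>0,
\]
which is impossible. Then $k(t)\ge k*\mathsf r(t)\ge k(t)\int_0^t\mathsf r$. Consequently $p+k*p=g$ implies $\sup|p|\le2\sup|g|$.

\emph{Step 2.} The Volterra equation $\mathcal V[p_1]=f$, with $p_1=0$ for $t<0$, has a unique locally bounded solution. Fix $t_1$ and let $\tau_1=T-t_1$. Take a cut-off $\beta$ with $\beta=0$ for $t\le t_1-\tau_1$, $\beta(t_1)=1$ and $|\dot\beta|\les1/\tau_1$. On $[t_1-\tau_1,t_1]$, freezing $\rho$ and $\delta$ at $t_1$ and commuting with $\beta$ produce errors $O(\sup_{[t_1-3\tau_1,t_1]}|p_1|)$. Apply Step 1 to $\beta p_1$, with $k(\sigma)=[2\log\rho(t_1)(\sigma+\delta(t_1)^2)]^{-1}$. We get
\[
|p_1(t_1)|\les s(t_1)^{-1}\Big((\mu s^{1/2})(t_1)+\sup_{[t_1-3\tau_1,t_1]}|p_1|\Big).
\]
For small $T$ the last term is absorbed, and $|p_1|\les\mu s^{-1/2}$.

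\emph{Step 3.} Regard $q_1=\tau^{1-L}p_1=O(s^{-3/2-\nu})$ as a function of $s$. On $[-T,T)$ put
\[
J=s^{-\nu}\int_s^\infty\sigma^\nu q_1(\sigma)\,d\sigma=O(s^{-1/2-\nu}),\qquad p_2=\frac{\tau^{L-1}J}{(2L-1)s}.
\]
Since $-dJ/ds=q_1+\nu J/s$, we have $J=\int_t^T(p_1+p_2)\tau'^{-L}dt'$. Moreover $|p_2|+\tau|\dot p_2|\les\mu s^{-1/2}$. By \eqref{Vlip},
\[
\cB[p_1+p_2]=f+\mathcal V[p_2]-\tau^{L-1}J=f+O(\mu s^{-1/2}\log s).
\]
So $f\mapsto p_1+p_2$ is a right inverse of $\cB$, up to an operator of norm $O(\log|\log T|/|\log T|)$. A Neumann series gives $\mathcal S$. Each operator involved is weak-$*$ continuous on bounded sets; for $f\mapsto p_1$ this follows from uniqueness. The series converges in norm, so $\mathcal S$ has the same property.
\end{proof}

\section{Solving the gluing system: proof of Theorem \ref{A}}\label{s7}

Let $\mathfrak B$ be the convex set of all $((p_j,b_j)_j,\Psi)$ satisfying \eqref{pb} and \eqref{Psi}. We use weak-$*$ convergence for $p_j$ and $b_j$, and locally uniform convergence on $\R^2\times[0,T)$ for $\Psi$ and $\nabla\Psi$.

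Given an element of $\mathfrak B$, let $Z_h(t)\in\mathcal Z$ be such that $h-\1_{B_1}Z_h$ is orthogonal to $\mathcal Z$. This function still satisfies \eqref{h}. Let $\Phi$ be the corresponding solution from Proposition \ref{lin}, and use it to form $F$. Define a new element by
\[
\hat p=\mathcal S\Big(\cB[p]+\frac{\cH_1}{2\pi}\Big),\qquad \hat b=b+\frac{\cH_2}{4\pi},\qquad \hat\Psi=\text{the solution from Proposition \ref{lout}.}
\]

\subsection{The map preserves $\mathfrak B$}
By Lemma \ref{proj} and Proposition \ref{lnl}, $|\hat p|\le\mu s^{-1/2}$ and $|\hat b|\les\mu s^{-1/2}$ for small $T$. It remains to prove
\begin{equation}\label{F}
|F|\les\varepsilon^2w\,\mathbf r^{\gamma-1},
\end{equation}
since then $\hat\Psi$ satisfies \eqref{Psi}. Near $q$, it suffices to bound a term by $w\rho^{-1}/(\la_*+r)$. Indeed $(\la_*+r)^{-1}\le\la_*^{-\gamma}r^{\gamma-1}$ and $\rho^{-1}\la_*^{-\gamma}\le\tau^{1/40}\les\varepsilon^2$.
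\begin{itemize}
\item $F^1$ is supported in $r_0\le r\le2r_0$, where it is $O(\varepsilon^2)$.
\item In $F^2$, the first term is $O(\mu\la_*/(r+\delta)^2)$ by \eqref{Z}. On $r\ge\la_*R$ we have $|\cN(\zeta U,v)|\les w/(Rr)$ and $\chi\le e^{-\rho^6/4}$. So $|F^2|\les w\rho^{-1}/(\la_*+r)$.
\item For $F^3$, note that $|\partial_t\eta_R|\les1/\tau$ and $|\varphi_t-Q\Phi_t|\les\tau^{-1}(|\Phi|+\langle y\rangle|\nabla\Phi|)$. Also $1/\tau\le(\la_*R)^{-2}$. By \eqref{Phi},
\[
|F^3|\les(\la_*R)^{-2}\alpha R^{3/2}\langle y\rangle^{-1}\les\tau^{L-1}\rho^{-1}/(\la_*+r).
\]
\item Outside the supports of the $\eta_R$ we have $|\cN(\tilde v,\tilde v)|\les\varepsilon^2w$. On the support of $\eta_R$, \eqref{Phi} gives $|\nabla\tilde v|\les\tau^{L-1}\rho^7$. There $\tau^{2L-2}\rho^{14}\le\tau^{L-1}\rho^{-1}/(\la_*R)$, because $\la_*\rho^{19}\le1$.
\end{itemize}
This proves \eqref{F}.

\subsection{The fixed point}
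The image of the map is relatively compact, by the H\"older bounds of Proposition \ref{lout}. To check continuity, take a convergent sequence in $\mathfrak B$. Then $P$ and $\xi$ converge uniformly, and $\Phi^{(0)}$ and $\nabla\Phi^{(0)}$ converge locally uniformly. The functions $h$, $\cH_1$ and $\cH_2$ are affine in $(\dot P,b)$, with coefficients that converge almost everywhere. So they converge weakly-$*$. By interior regularity and the uniqueness in Proposition \ref{lin}, $\Phi$ and $\nabla\Phi$ converge locally uniformly. Hence $F$, which is also affine in $(\dot P,b)$, converges weakly-$*$. The convergence of $(\hat p,\hat b,\hat\Psi)$ follows.

The Schauder--Tychonoff theorem gives a fixed point. There $\cH_2=0$, and applying $\cB$ to $p=\hat p$ gives $\cH_1=0$. So $Z_h=0$, and \eqref{inner} and \eqref{outer} hold. The map \eqref{ansatz} solves \eqref{flow} weakly, has bounded gradient before time $T$, and has $u(\cdot,0)\in C_c^\infty$. It is therefore smooth.

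\subsection{Conclusion}
The term $F$ belongs to $L^\infty_tL^2_x$ on compact sets, and $|F|\les|\nabla\Psi|$ far from the points $q_j$. Hence $\Psi\in C([0,T];H^1\cap L^\infty)$. By Lemma \ref{corr} and dominated convergence, $\zeta\Phi^{(0)}$ also converges in $H^1\cap L^\infty$. So $v(t)\to u_*\in H^1\cap W^{1,\infty}$.

By \eqref{Phi}, $\eta_R\varphi\to0$ in $L^\infty\cap\dot H^1$. At the fixed point $|b|\les\mu s^{-1/2}$, so $|\xi-q|=o(\la_*)$. With \eqref{par}, this gives $\zeta U-Q_0\omega((x-q)/\la_{L,\kappa})\to0$ in $L^\infty\cap\dot H^1$. Away from the points $q_j$, the gradient of $u$ is bounded.

If $N=1$, $q_1=0$ and $Q_1=I$, every step commutes with the action $u\mapsto\operatorname{diag}(O,1)u(O^{-1}\cdot)$ of $O(2)$. Restricting to the invariant part of $\mathfrak B$ gives a corotational solution. \qed

\section{Corotational solutions: reduction to one bubble}\label{s8}

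From now on $u$ is as in Theorem \ref{B}, and constants may depend on $u$.

\subsection{A system in four dimensions}
The flow reads $f_t=f_{rr}+f_r/r-f/r^2+2fg_r/r$ and $g_t=g_{rr}+g_r/r-2ff_r/r$. Regard
\[
\phi=f/r,\qquad k=g_r/r-\phi^2
\]
as smooth radial functions on $\R^4$. From here on, $\Delta$, balls and integrals refer to $\R^4$, and $d=(\tau+r^2)^{1/2}$. The system becomes
\begin{equation}\label{4d}
\phi_t=\Delta\phi+V\phi,\qquad (k+\phi^2)_t=\Delta k,\qquad V=2\phi^2+2k .
\end{equation}
The bubble corresponds to $k=0$ and $\phi_\la=2\la/(\la^2+r^2)$, and $\int2\phi_\la^3=8\pi^2\la$.

By \eqref{bdd}, the quantities $\|\nabla\phi\|_2$, $\|\phi\|_4$, $\|k\|_2$, $\sup|f|$ and $\int f^2dr/r$ are bounded. On an annulus the equations for $(f,g)$ are one-dimensional, and their nonlinear terms are bounded in $L^\infty_tL^2_r$. Interior estimates and scaling therefore give, for $t\ge T/2$ and $r\le1$,
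\begin{equation}\label{sc}
|\partial_r^i\partial_t^j\phi|\les r^{-1-i-2j},\qquad |\partial_r^i\partial_t^jk|\les r^{-2-i-2j},
\end{equation}
and uniform bounds for $r\ge1$. So $(\phi,k)\to(\phi_*,k_*)$ locally smoothly in $r>0$, and likewise $u\to u_*$. Since $\phi_*\in L^4$ and $k_*\in L^2$, we have $r|\phi_*|+r^2|k_*|\to0$ as $r\to0$.

The density $\frac12(|\nabla\phi|^2-\phi^4+k^2)$ has a bounded integral, and by \eqref{4d} it dissipates at the rate $\phi_t^2+|\nabla k|^2$. Using a cut-off we obtain
\begin{equation}\label{diss}
\int_{T/2}^T\int_{B_1}\phi_t^2+|\nabla k|^2<\infty .
\end{equation}

\subsection{Bubble decomposition}

\begin{lemma}\label{dec}
\emph{(i)} Let $t_n\to T$ and $r_n\to0$. A subsequence of $(r_n\phi,r_n^2k)(r_nr,t_n+r_n^2t)$, $-1\le t\le0$, converges locally smoothly in $r>0$ to $(0,0)$ or to some $(\pm\phi_\la,0)$. If $T-t_n\les r_n^2$, the limit is zero.

\emph{(ii)} There are $J\ge0$, fixed signs, and smooth functions $\la_1\ll\dots\ll\la_J\ll\sqrt\tau$ such that $e=\phi-\phi_*-\sum_i\pm\phi_{\la_i}$ satisfies
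\[
\sup_{r\le1}\big(r|e|+r^2|e_r|+r^2|k-k_*|\big)\to0\quad\text{as }t\to T .
\]
\end{lemma}

\begin{proof}
(i) Compactness follows from \eqref{sc}. By \eqref{diss}, the limit has $\phi_t=0$ and $\nabla k=0$. So $k=0$, because $k\in L^2$. In the variable $\log r$, the function $f=r\phi$ then solves $f''=f-2f^3$ with finite energy. Hence it is zero or a translate of $\pm\operatorname{sech}$. If $T-t_n\les r_n^2$, the same argument applies up to time $T$. The limit then equals a blow-up of $\phi_*$, which is zero.

(ii) Choose $r_0$ with $|r\phi_*|<1/4$ on $(0,r_0]$. Call $r<r_0$ a peak of $f(\cdot,t)$ if $f_r=0$ and $|f|\ge1/2$ there. By (i), for $t$ near $T$ every peak has $|f|\ge3/4$ and $r^2|f_{rr}|\ge1/2$. Peaks cannot reach $r_0$, and they cannot reach $0$ before time $T$. So they form a fixed finite number of smooth curves $\la_1<\dots<\la_J$. Each non-zero limit in (i) has exactly one peak. This peak is non-degenerate, so it is the limit of exactly one peak of $f$. If the separation of scales or the stated convergence failed along a sequence, (i) would give a contradiction.
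\end{proof}

\subsection{Estimates at a fixed time}
Suppose $J\ge1$. Replacing $f$ by $-f$, we may assume that the innermost bubble is positive. Fix $0\le\beta\in C_c^\infty((\frac14,\frac12))$ with $\beta\not\equiv0$. By the implicit function theorem there is a smooth $\la(t)=\la_1(t)(1+o(1))$ such that
\begin{equation}\label{orth}
\tp:=\phi-\phi_\la\quad\text{satisfies}\quad\int\tp\,\beta(r/\la)=0 .
\end{equation}
Let $a=a(t)\le1$ be a $C^1$ radius such that $\la\le\epsilon_0a$, and $r|\tp|\le\epsilon_0$ on $(0,a]$. Here $\epsilon_0$ is a small constant. Let $k=k_0+k_1$ be any radial splitting on $B_a$ with $k_1(a)=0$. Write $\|\cdot\|$ for the norm of $L^2(B_a)$, and set
\begin{gather*}
b_0=|\phi(a)|,\qquad b_1=a|\phi_r(a)|+a^2|\phi_t(a)|,\qquad \ell=\log(a/\la),\qquad \cD=\|\phi_t\|^2+\|\nabla k_1\|^2,\\
\cX=\cD^{1/2}+\|k_0\phi\|+b_1+a^2b_0^3,\qquad \cY=\cX+b_0,\qquad \Lambda=\int_\la^a\phi\,r\,dr,\\
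\cE=\frac12\int_{B_a}\big(|\nabla\phi|^2-\phi^4+k_1^2\big)-\frac12\int_{\R^4}\big(|\nabla\phi_1|^2-\phi_1^4\big).
\end{gather*}

\begin{lemma}\label{static}
With constants independent of $a$ and of the splitting,
\begin{gather}
|\tp|\les\cY\log^{1/2}(ea/r),\qquad |\dot\la|\les\cD^{1/2},\qquad \la\les\|\phi\|,\qquad \la\ell^{1/2}\les\|\phi\|+a^2\cY,\label{sa}\\
|\cE|\les a^2\cX^2+\la b_0+a^4b_0^4,\label{sb}\\
\int_{B_a}|V\phi-2\phi_\la^3|\les a^3\cY^2+a^2\|k_0\phi\|,\label{sd}\\
|\dot\Lambda-2\phi(a)|\les\cX+a\cY^2+|a\dot a|b_0+\|k_0\|_\infty\int_0^a|f|\,dr .\label{se}
\end{gather}
\end{lemma}

\subsection{There is exactly one bubble}

\begin{prop}\label{one}
$J=1$.
\end{prop}

\begin{proof}
Suppose $J=0$. Then $|V|\le\frac34r^{-2}$ near $(0,T)$, and the barrier $Cr^{-1/2}$ gives $|\phi|\les r^{-1/2}$. Interior estimates give $|(\phi^2)_t|\les r^{-3}$, so the barrier $C/r$ gives $|k|\les1/r$. Thus $|V|\les1/r$ and $|V\phi|\les r^{-3/2}$. The barrier $C(2-r^{1/2})$ shows that $\phi$ is bounded, and then so is $r\phi_r$. Hence $|\nabla u|\les|\phi|+r|\phi_r|+r|V|$ is bounded, a contradiction.

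Suppose $J\ge2$. Let $t_n\to T$, $\mu=\la_2(t_n)$ and $I=[t_n-\mu^2,t_n]$. By Lemma \ref{dec}(i), the solution rescaled by $\mu$ converges on $I$ to $\pm\phi_1$. So $\la_2/\mu\to1$ and $\la/\mu\to0$ uniformly on $I$. Apply Lemma \ref{static} with $a=\theta\mu$, where $\theta$ is a small constant, and with $k_0=k(a,t)$. As $n\to\infty$,
\[
\mu\phi(a)=\pm2+O(\theta^2)+o(1),\qquad \mu(b_1+a^2b_0^3)=O(\theta^2)+o(1),\qquad \mu^2k_0=o(1).
\]
Moreover $\int_I\cD\to0$ by \eqref{diss}. Integrating \eqref{se} shows that $\Lambda$ changes by $\mu(\pm4+O(\theta)+o(1))$ on $I$. But $|\Lambda|\les a=\theta\mu$. For small $\theta$ this is a contradiction.
\end{proof}

\section{Classification of the rates: proof of Theorem \ref{B}}\label{s9}

\subsection{A localized energy inequality}
Take $a=\theta\sqrt\tau$, where either $\theta$ is a small constant or $\theta=s^{-1/16}$. Assume that, as $t\to T$,
\begin{equation}\label{adm}
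\la/a\to0,\qquad \tau k(a,t)\to0,\qquad f(a,t)/\theta^2\to0 .
\end{equation}
For constant $\theta$ this holds by Lemma \ref{dec}. Let $k_0$ solve the heat equation in $\{r<a(t),\ t>t_0\}$, with $k_0=k$ on $r=a$ and $k_0\equiv k(a(t_0),t_0)$ at $t=t_0$. By the maximum principle, $\varkappa:=\tau\|k_0\|_\infty$ tends to zero. It is as small as we wish on $[t_0,T)$ if $t_0$ is close to $T$. Put $\cP=\|\phi\|/\tau$.

\begin{lemma}\label{energy}
Let $K\ge1$. Suppose that $\theta$ is small and $t_0$ is close to $T$, depending on $K$. For $0<\tau_1\le T-t_0$ let $\chi=\min\{(\tau/\tau_1)^{1/2},(\tau_1/\tau)^K\}$. Then
\[
\frac{\|\phi(T-\tau_1)\|^2}{\tau_1}+\int_{t_0}^T\chi\,(\cD+\cP^2)\,dt\les\tau_1^K+\int_{t_0}^T\chi\,\big(b_1^2+(\theta^4+\ell^{-1/2})b_0^2\big)\,dt .
\]
\end{lemma}

\begin{proof}
By \eqref{sc}, $\|\phi\|^2\les a^2$. Since $|\dot a|\le a/\tau$,
\begin{equation}\label{L2}
-\frac d{dt}\|\phi\|^2\le2\tau\cP\cD^{1/2}+C\tau\theta^4b_0^2 .
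\end{equation}
Multiply by $\chi/\tau$, whose time derivative is at least $\chi/(2\tau^2)$, and integrate by parts. This gives
\begin{equation}\label{hardy}
\int\chi\cP^2\les\int\chi(\cD+\theta^4b_0^2).
\end{equation}
Integrating \eqref{L2} over $(T-\tau_1,T)$ bounds $\|\phi(T-\tau_1)\|^2/\tau_1$ by the same quantity.

Next, $(k_1)_t=\Delta k_1-2\phi\phi_t$ and $k_1(a)=0$. Therefore
\[
\dot\cE=-\cD+2\int_{B_a}k_0\phi\phi_t+2\pi^2a^3\Big(\phi_r\phi_t+\frac{\dot a}2(\phi_r^2-\phi^4)\Big)\Big|_{r=a}.
\]
Let $\mathcal R=\varkappa^2\cP^2+b_1^2+\theta^4b_0^2$. Since $ab_0\le\theta^2$, we get $\dot\cE\le-\frac12\cD+C\mathcal R$ and $\cX^2\les\cD+\mathcal R$. By \eqref{sa}, $\la b_0/\tau\les\ell^{-1/2}b_0(\cP+\cY)$. So \eqref{sb} gives
\[
|\cE|/\tau\les\theta^2\cD+\mathcal R+\ell^{-1/2}(\cD+\cP^2+b_0^2).
\]
Multiply the inequality for $\dot\cE$ by $\chi$ and integrate. The energy $\cE$ is bounded, $\mathcal R\les1/\tau$, and $|\dot\chi|\le K\chi/\tau$. Hence $\int\chi\cD$ is finite, and
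\[
\frac12\int\chi\cD\le C_{t_0}\tau_1^K+CK\int\chi\big(\theta^2\cD+\mathcal R+\ell^{-1/2}(\cD+\cP^2+b_0^2)\big).
\]
The factors $\theta^2$, $\varkappa^2$ and $\ell^{-1/2}$ are small. By \eqref{hardy}, the terms containing $\cD$ and $\cP$ on the right can be absorbed.
\end{proof}

\subsection{Expansion at the singular point}
Let $h_n$ be the radial caloric polynomial of parabolic degree $2n$, homogeneous about $(0,T)$, with $h_n(0,t)=\tau^n$. In terms of Laguerre polynomials, $h_n=\frac{\tau^n}{n+1}L_n^{(1)}(r^2/4\tau)$. So $h_n$ changes sign $n$ times, at fixed values of $r/\sqrt\tau$. Put
\[
\Omega_\vr=\{d<\vr\},\qquad M(\vr)=\vr^{-6}\iint_{\Omega_\vr}|\phi| .
\]
By Lemma \ref{dec}, $\vr M(\vr)\to0$. We argue by induction on $n\ge0$, under the hypothesis
\begin{equation}\label{Hn}
M(\vr)\les\vr^{2n-1},
\end{equation}
which holds for $n=0$. Take $K=2n+3$, a constant $\theta$ and a time $t_0$ as in Lemma \ref{energy}, and let $\vr_0^2=T-t_0$. Introduce the envelope
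\[
\oM(\vr)=\sup_{0<\sigma\le\vr_0}\min\Big(\frac\vr\sigma,\frac\sigma\vr\Big)\frac{M(\sigma)}{\sigma^{2n}},\qquad \mathsf m(\vr)=\vr^{2n}\oM(\vr).
\]
Then $\vr\les\oM(\vr)\les1/\vr$ and $\oM(\sigma)\le\max(\vr/\sigma,\sigma/\vr)\oM(\vr)$. Also $\vr\,\mathsf m(\vr)\to0$.

\smallskip\noindent$\bullet$ {\bf The source is relatively small.}
By \eqref{sc}, interior estimates for the linear equation of $\phi$ give $b_0+b_1\les M(2\sqrt\tau)$. So Lemma \ref{energy} with $\tau_1=\vr^2$, together with \eqref{sa}, gives
\begin{equation}\label{crude}
\int\chi(\cY^2+\cP^2)\,dt\les\vr^2\mathsf m^2,\qquad \la(T-\vr^2)\les\vr^2\mathsf m .
\end{equation}
Use \eqref{sd} for $r<a$. For $r\ge a$, use $\iint_{\Omega_\vr}d^{-2}|\phi|\les\vr^4\mathsf m$, which follows by dyadic decomposition. For $\la$, use the last bound in \eqref{sa}. With the Cauchy--Schwarz inequality in time, we obtain
\begin{equation}\label{source}
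\iint_{\Omega_\vr}|V\phi-2\phi_\la^3\1_{r<a}|\les\epsilon_1\vr^4\mathsf m,\qquad \int_{T-\vr^2}^T\la\,dt\les\epsilon_2\vr^4\mathsf m,
\end{equation}
where
\[
\epsilon_1(\vr)=\vr\,\mathsf m+\sup_{\tau\le\vr^2}\varkappa+\sup_{\Omega_\vr\cap\{r\ge a\}}d^2|V|,\qquad \epsilon_2(\vr)=\sup_{\tau\le\vr^2}\ell^{-1/2}.
\]
Both tend to zero with $\vr$. In particular $\iint_{\Omega_\vr}|V\phi|\les(\epsilon_1+\epsilon_2)\vr^4\mathsf m$.

\smallskip\noindent$\bullet$ {\bf Taylor expansion.}
In $\Omega_{\vr_0}$, $\phi$ is the sum of the heat potential of $V\phi\1_{\Omega_{\vr_0}}$ and an integrable radial caloric function. The latter equals $\sum_{i\le n}c_ih_i+O(d^{2n+2})$. Against a radial source, the Taylor polynomial in $K_{2n+1}$ acts as $\sum_{i\le n}h_i(x,t)\Gamma_i(z,\tau')$, where
\[
\Gamma_i=\frac{(-1)^i}{i!}\partial_{\tau'}^i\Gamma(z,\tau'),\qquad |\Gamma_i|\les D^{-4-2i},\qquad \Gamma_i(0,\tau')=\frac{i+1}{16\pi^2\,\tau'^{\,i+2}} .
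\]
Define
\[
A(\vr)=c_n+\iint_{\Omega_{\vr_0}\setminus\Omega_\vr}\Gamma_nV\phi,\qquad \tilde c_i=c_i+\iint_{\Omega_{\vr_0}}\Gamma_iV\phi\quad(i<n).
\]
The last integrals converge by \eqref{source}, which also gives $|A|\les1/\vr$.

We estimate the mean of $|\phi-\sum_{i<n}\tilde c_ih_i-A(\vr)h_n|$ over $\Omega_\vr$, one dyadic shell $D\sim\sigma$ at a time. For $\sigma\ge4\vr$ we use \eqref{K}. For smaller $\sigma$ we use $\int\Gamma\,dx=1$ and the bounds on $\Gamma_i$. In both cases the shell contributes at most
\[
C\vr^{2n}\min(\vr/\sigma,\sigma/\vr)^2\,(\epsilon_1+\epsilon_2)(\sigma)\,\oM(\sigma).
\]
The total is $o(\vr^{2n-1})$, so \eqref{Hn} forces $\tilde c_i=0$ for $i<n$. Therefore
\begin{equation}\label{exp}
\vr^{-6}\iint_{\Omega_\vr}|\phi-A(\vr)h_n|\les\epsilon\,\mathsf m,\qquad |A(\sigma)-A(\vr)|\les\epsilon\,\oM(\vr)\quad(\vr/2\le\sigma\le\vr),
\end{equation}
where $\epsilon(\vr)=\vr+\sum_{\sigma\text{ dyadic}}\min(\vr/\sigma,\sigma/\vr)(\epsilon_1+\epsilon_2)(\sigma)$ tends to zero.

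\begin{lemma}\label{dich}
Under \eqref{Hn}, one of the following holds.
\begin{enumerate}
\item[(a)] $M(\vr)\les\vr^{2n+1}$; that is, \eqref{Hn} holds for $n+1$.
\item[(b)] For small $\vr$ we have $A\ne0$, $\oM\sim|A|$, and $A(\sigma)/A(\vr)=1+O(\epsilon(\vr))$ for $\vr/2\le\sigma\le\vr$. In particular $|A(\vr)|=\vr^{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(\vr)=\vr^{-2n}M(\vr)$. By \eqref{exp}, $G=C_n|A|+o(\oM)$ with $C_n>0$, and $G(2^{\pm1}\vr)=G(\vr)+o(\oM(\vr))$. Given a small $\vr$, choose $\sigma$ that attains the supremum in $\oM(\vr)$ up to a factor $1.1$. Then $\oM(\sigma)\le1.1\,G(\sigma)$.

If $\sigma$ is below a fixed threshold, it follows that $G(2^{\pm1}\sigma)\ge0.9\,G(\sigma)$. Unless $\vr/2\le\sigma\le2\vr$, moving $\sigma$ towards $\vr$ by a factor $2$ would then gain a factor $1.8$, which is impossible. So in this case $\oM(\vr)\les G(\vr)$. If $\sigma$ is above the threshold, then $\oM(\vr)\les\vr$. In both cases $\oM\les|A|+\vr$.

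If $|A(\vr)|\le\vr$ for all small $\vr$, we get (a). Otherwise $|A(\vr)|\ge\vr$ for some arbitrarily small $\vr$. By \eqref{exp}, $|A|$ loses at most a factor $3/4$ when $\vr$ is halved. So the inequality persists along the dyadic scales below $\vr$, and we get (b).
\end{proof}

For $n=0$, both alternatives give $M(\vr)\les\vr^{-1/10}$. By \eqref{crude}, $\la\les\tau^{3/4}$.

\begin{lemma}\label{Vb}
Near $(0,T)$ we have $|V|+|k|\les(d/r)^{12}d^{-3/2}$.
\end{lemma}

\begin{proof}
Interior estimates on the backward cylinder of radius $r/2$ about $(x,t)$ bound $\phi$ and its scaled derivatives by $C(d/r)^6d^{-1/10}$. By \eqref{4d}, $V_t-\Delta V=-2\Delta(\phi^2)$. So $V=-2\Delta\Gamma*(\zeta\phi^2)+O(1)$, where $\zeta$ is a space-time cut-off equal to $1$ near $(0,T)$. The part of $\phi^2$ within parabolic distance $r/4$ of $(x,t)$ contributes $O((d/r)^{12}d^{-1/5})$. For the rest, H\"older's inequality and the $L^4$ bound give
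\[
\vr^{-6}\iint_{\Omega_\vr}\phi^2\les M(\vr)^{2/3}\vr^{-4/3}\les\vr^{-3/2}.
\]
The kernel $\Delta\Gamma$ is bounded by the parabolic distance to the power $-6$. Summing over dyadic $\vr\ge d$ gives $O((d/r)^6d^{-3/2})$. Finally $k=V/2-\phi^2$.
\end{proof}

Consequently, for every $n$ satisfying \eqref{Hn},
\begin{equation}\label{eps}
\epsilon_1(\vr)\les\vr^{1/2},\qquad \epsilon(\vr)\les|\log\vr|^{-1/2}.
\end{equation}

\subsection{The order of vanishing is finite}
We use two known results.
\begin{itemize}
\item \emph{Backward uniqueness} \cite{ESS}. Let $\psi$ be a bounded smooth solution of $|\psi_t-\Delta\psi|\le C|\psi|$ in $\{|x|>r_1\}\times(t_1,T]$. If $\psi(\cdot,T)=0$, then $\psi\equiv0$.
\item \emph{Zero number} \cite{An}. Let $\psi$ solve a linear parabolic equation with smooth coefficients on a compact interval, and suppose that it does not vanish at the end points. Then its number of zeros is finite after the initial time and is non-increasing. It drops whenever a multiple zero occurs. Smoothly moving end points are reduced to fixed ones by a change of variables.
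\end{itemize}

\begin{prop}\label{finite}
Alternative (b) of Lemma \ref{dich} occurs for some $n$.
\end{prop}

\begin{proof}
Suppose not. Then $M(\vr)=O(\vr^m)$ for all $m$. By interior estimates, $\phi(y\sqrt\tau,t)=O(\tau^m)$ for all $m$ and each fixed $y>0$.

If $\phi_*\equiv0$, backward uniqueness outside every ball would give $\phi\equiv0$ for $t>T/2$. So $\phi_*(r_1)\ne0$ for some $r_1>0$. For $t$ near $T$, $\phi$ is non-zero at $r=\la(t)$ and at $r=r_1$. Hence it has at most $n_0$ zeros in $[\la(t),r_1]$, for some fixed $n_0$. Fix $n>n_0$.

We construct a second solution of the linear equation, which behaves like $h_n$. Let $\gamma=1/40$ and $\mathsf w=d^{2n+\gamma}(d/r)^{1/2}$. Let $\tilde V=V\1_{R\la/2<r<2r_1}$, where $R$ is a large constant. On $B_{2r_1}\times(t_2,T)$ consider
\[
\psi=h_n+\mathcal K\psi,\qquad \mathcal K\psi=\int_{t_2}^T\!\!\int K_{2n}\tilde V\psi .
\]
By \eqref{sc} and Lemma \ref{Vb}, $r^2|V|\les\min(1,(d/r)^{10}d^{1/2})\le(d/r)^{1/2}d^\gamma$. So Lemma \ref{kernel}(ii) gives $|\mathcal Kh_n|\les\mathsf w$.

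We claim that $\mathcal K$ is a contraction for the norm $\sup|\psi|/\mathsf w$. By Lemma \ref{dec}, $r^2|\tilde V|$ is as small as we wish for $r\le\vr_1$, provided $R$ is large, $\vr_1$ is small and $t_2$ is close to $T$. This part of $\mathcal K$ has small norm by Lemma \ref{kernel}(ii). For $r\ge\vr_1$ the potential is bounded. By \eqref{K}, that part has norm at most $C(\vr_1)(T-t_2)$. This proves the claim. We obtain a radial solution of $\psi_t=\Delta\psi+\tilde V\psi$ with $\psi=h_n+O(\mathsf w)$.

Choose $t_3>t_2$, close to $T$, at which all zeros of $\phi$ in $[R\la,r_1]$ are simple. For small $c>0$, the function $\phi+c\psi$ has at most $n_0$ zeros there at time $t_3$. It does not vanish at the end points for $t\ge t_3$. Indeed, at $r=R\la$ we have $\phi\gtrsim1/\la$ and $|\psi|\les\la^{-1/2}$, while at $r=r_1$ we have $|\phi|\gtrsim1$ and $|\psi|\les1$. So $\phi+c\psi$ has at most $n_0$ zeros at all later times. But at $r=y\sqrt\tau$ it equals $ch_n+o(\tau^n)$. It therefore has at least $n$ zeros for $t$ near $T$, a contradiction.
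\end{proof}

\subsection{The rate}
Fix $n$ as in Proposition \ref{finite}. Write $A=A(\sqrt\tau)$ and $B=|A|\tau^n$. By \eqref{eps}, $A$ changes by a factor $1+O(s^{-1/2})$ when $\tau$ is halved. In particular $\log|A|=O(s^{1/2})$.

\smallskip\noindent$\bullet$ {\bf Improved dissipation.}
We now take $\theta=s^{-1/16}$. Condition \eqref{adm} holds by Lemma \ref{Vb} and the bounds on $M$ and $\la$. Moreover $\|k_0\|_\infty\les s\tau^{-3/4}$ and $\ell\gtrsim s$.

Consider the backward cylinder of radius $a/2$ about $(a,t)$. By \eqref{exp} and \eqref{eps}, the mean of $|\phi-Ah_n|$ there is $O(\theta^{-6}s^{-1/2}B)=O(s^{-1/8}B)$. By Lemma \ref{Vb} and interpolation with \eqref{sc}, $a^2V$ and its scaled derivatives are $O(\tau^{1/5})$ there. Apply interior estimates to $\phi-Ah_n$. Since $\theta^2=s^{-1/8}$, we get
\begin{equation}\label{bdry}
\phi(a)=A\tau^n+O(s^{-1/8}B),\qquad b_1\les s^{-1/8}B .
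\end{equation}
Lemma \ref{energy} with $K=2n+3$ now gives, for $\tau_1=\tau$,
\begin{equation}\label{fine}
\|\phi(t)\|\les s^{-1/8}\tau B,\qquad \int\chi\cX^2\les s^{-1/4}\tau B^2,\qquad \int\chi\cY^2\les\tau B^2 .
\end{equation}

\smallskip\noindent$\bullet$ {\bf The scale in terms of $A$.}
By \eqref{sa} and \eqref{fine}, $\la\les\tau B$. Hence $\int_0^a|f|\,dr\les\la\ell+a^2\cY\les s\tau B+a^2\cY$. Also $\Lambda\to0$. Integrate \eqref{se} over $(t,T)$, using \eqref{bdry}, \eqref{fine} and the Cauchy--Schwarz inequality. We obtain
\[
\Lambda(t)=-\frac{2A\tau^{n+1}}{n+1}+O(s^{-1/8}\tau B).
\]
By \eqref{fine}, each interval $[t,t+\tau s^{-2}]$ contains a time at which $\cY\les sB$. At such a time, split $\Lambda$ at $a_1=\sqrt\tau s^{-2}$. By \eqref{sa} and \eqref{fine},
\[
\int_\la^{a_1}|\tp|\,r\,dr\les s^{-2}\tau B,\qquad \int_{a_1}^a|\phi|\,r\,dr\les\|\phi\|\log^{1/2}(a/a_1)\les s^{-1/9}\tau B .
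\]
Therefore
\[
\la\log\frac{\la^2+a_1^2}{2\la^2}=-\frac{2A\tau^{n+1}}{n+1}\big(1+O(s^{-1/9})\big).
\]
It follows that $A<0$, and that the logarithm equals $(2n+1)s+O(s^{1/2})$. Across the interval, $\la$ varies by $O(s^{-9/8}\tau B)$, because $|\dot\la|\les\cD^{1/2}$. So at all times near $T$,
\begin{equation}\label{laA}
\la=\frac{2|A|\tau^{n+1}}{(n+1)(2n+1)s}\big(1+O(s^{-1/9})\big).
\end{equation}

\smallskip\noindent$\bullet$ {\bf The equation for $A$.}
Let $\vr/2\le\sigma\le\vr$. In the integral that defines $A(\sigma)-A(\vr)$, replace $V\phi$ by $2\phi_\la^3\1_{r<a}$, with the constant $\theta$ of \eqref{source}. By \eqref{source} and \eqref{eps}, the error is $O(\vr^{1/2}|A|)$. All but a fraction $O(\la/\vr)$ of the mass $8\pi^2\la$ of $2\phi_\la^3$ lies in $r^2\le\la\vr$. Since $\la/\vr\les\vr^{1/2}$,
\[
A(\sigma)-A(\vr)=8\pi^2\int_{\sigma^2}^{\vr^2}\Gamma_n(0,\tau)\la\,d\tau+O(\vr^{1/2}|A|)=\frac{n+1}2\int_{\sigma^2}^{\vr^2}\frac{\la\,d\tau}{\tau^{n+2}}+O(\vr^{1/2}|A|).
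\]
Insert \eqref{laA} and recall that $A<0$. We find that $\log|A|+\frac1{2n+1}\log s$ changes by $O(s^{-10/9})$ on each interval of length one in $s$. So it converges, and $|A|=c\,s^{-1/(2n+1)}(1+O(s^{-1/9}))$ for some $c>0$. With $L=n+1$, \eqref{laA} becomes
\[
\la(t)=\la_{L,\kappa}(t)\big(1+O(s^{-1/9})\big)\qquad\text{for some }\kappa>0 .
\]
The convergence in Theorem \ref{B} follows from Lemma \ref{dec}(ii), since $f=r\phi$ and $rg_r=r^2k+f^2$. Finally $\phi(\la,t)>0$, while $\phi(a,t)<0$ by \eqref{bdry}. \qed

\subsection{Proof of Corollary \ref{C}}
For corotational maps, $\int_{\R^2}u\cdot(u_{x_1}\wedge u_{x_2})=-3\pi\int_0^\infty f^2g_r\,dr$. So if $f\ge0$ and $\int f^2g_r\,dr>0$, a large multiple of the map has negative energy.

Blow-up follows from the concavity argument, as in \cite{HTW}. Let $y=\frac12\|u\|_2^2$. Then $\dot y=-3E_H+\frac12\|\nabla u\|_2^2\ge-3E_H>0$, and
\[
-\dot E_H=\|u_t\|_2^2\ge\frac{\dot y^2}{2y}\ge-\frac32E_H\frac{\dot y}y .
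\]
Hence $-E_H\ge cy^{3/2}$ and $\dot y\ge3cy^{3/2}$, so the solution is not global. By the maximum principle for the first equation of \eqref{4d}, $f$ remains non-negative. By the last assertion of Theorem \ref{B}, \eqref{bdd} must fail. \qed

\appendix
\section{Proof of technical lemmas}

\begin{proof}[Proof of Lemma \ref{ident}]
We have
\[
\cN(U,\varphi)\cdot Z-\cN(U,Z)\cdot\varphi=-\partial_{x_1}\det(\varphi,U_{x_2},Z)-\partial_{x_2}\det(U_{x_1},\varphi,Z).
\]
Take $\varphi=Ax$ and $Z=Z_{E,b}$, and apply Green's formula to $L_U\varphi\cdot Z-\varphi\cdot L_UZ$ on large discs. By \eqref{Z}, the determinants contribute nothing in the limit. The remaining boundary term tends to $4\int_{\mathbb S^1}Ae\cdot Ee\,de=4\pi A:E$. The other two identities follow from $Z_{0,b}=-b\cdot\nabla U$, $Z_{P,0}=-(x-\xi)\cdot\nabla U$ and $U_{x_i}\cdot U_{x_j}=\frac12|\nabla U|^2\delta_{ij}$.
\end{proof}

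\begin{proof}[Proof of Lemma \ref{spec}]
By the identity above, $L_W-\Delta$ is a symmetric first-order operator. Its coefficients are bounded, so $L_W$ is self-adjoint.

By \cite[Lemma 2.1]{SWZZ}, $L_W$ preserves the splitting into $W^\perp$ and the $W$-direction. On $W^\perp$ it is the Jacobi operator of the energy-minimizing harmonic map $W$, so $\mathcal Q\ge0$ there. In the $W$-direction it acts as $\Delta+8(1+|y|^2)^{-2}$. The ground state of this operator, multiplied by $W$, gives $Y$.

The form $\mathcal Q$ is conformally invariant. It extends to $H^1(\mathbb S^2)$ as a compact perturbation of the Dirichlet form. In the $W$-direction it becomes $\int_{\mathbb S^2}|\nabla\psi|^2-2\psi^2$, so $\mathcal Q$ has index one. Its null space has dimension nine \cite{CM}, and therefore equals $\mathcal Z\oplus\R^3$. The condition $\int\varphi\cdot Y=0$ says that $\varphi$ is $\mathcal Q$-orthogonal to the negative direction $Y$. On that subspace, $\mathcal Q$ is non-negative, and coercive modulo its null space.
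\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
A derivative of $\Gamma$ of parabolic order $j$ is bounded by the parabolic distance to the pole, raised to the power $-\mathsf n-j$. Taylor's formula then gives \eqref{K}. Now sum over dyadic shells in $D$. The terms of \eqref{K} that do not contain $\Gamma$ contribute $O(d^{m-1+\gamma})$ in (i) and $O(d^{m+\gamma})$ in (ii). The term with $\Gamma$, integrated first in time, contributes
\[
d^{m-1}\int_{|z|\le4d}\frac{|z|^{\gamma-1}}{|x-z|}\,dz\les d^{m-1+\gamma}\quad\text{in (i)},\qquad
d^{m+\gamma+\frac12}\int_{\R^4}\frac{|z|^{-5/2}}{|x-z|^2}\,dz\les\frac{d^{m+\gamma+\frac12}}{|x|^{1/2}}\quad\text{in (ii)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{static}]
\emph{The remainder.} We have
\[
\Delta\tp+6\phi_\la^2\tp=G:=\phi_t-2k\phi-6\phi_\la\tp^2-2\tp^3 .
\]
Rescale to $\la=1$. The homogeneous equation has the solution $Z=(1-r^2)/(1+r^2)^2$. It has a second solution $\tilde Z=O(1+r^{-2})$, with $r^3(Z\tilde Z_r-Z_r\tilde Z)=1$. Thus
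\[
\tp=cZ+\tilde Z\int_0^rZG\,\sigma^3d\sigma-Z\int_1^r\tilde ZG\,\sigma^3d\sigma .
\]
By \eqref{orth}, $|c|\les\|G\|$. The Cauchy--Schwarz inequality gives $|\tp|\les\|G\|\langle\log(r/\la)\rangle^{1/2}$. Hence $\|\phi_\la^2\tp\|+\|\Delta\tp\|\les\|G\|$. From $r^3\tp_r=\int_0^r\Delta\tp\,\sigma^3d\sigma$ and Hardy's inequality, $r|\tp_r|+\|\tp_r/r\|\les\|G\|$.

Integrating $\tp^6r^3$ by parts, and using $r|\tp|\le\epsilon_0$, gives
\[
\|\tp^3\|\les\epsilon_0^2\|\tp_r/r\|+a^2|\tp(a)|^3 .
\]
Also $\|\phi_\la\tp^2\|^2\le\|\phi_\la^2\tp\|\,\|\tp^3\|$ and $\|k_1\phi\|\les\|k_1/r\|\les\cD^{1/2}$. For small $\epsilon_0$ we conclude that
\[
\|G\|\les\cD^{1/2}+\|k_0\phi\|+a^2|\tp(a)|^3 .
\]
Next, $\la/a^2\les a|\partial_r\phi_\la(a)|\les b_1+\|G\|$ and $a^2|\tp(a)|^3\les a^2b_0^3+\epsilon_0^2\la/a^2$. So $\|G\|\les\cX$, and we have proved
\begin{equation}\label{pt}
\la\les a^2\cX,\quad r|\tp_r|\les\cX,\quad |\tp|\les\cX\langle\log(r/\la)\rangle^{1/2},\quad |\tp-\tp(a)|\les\cX\log^{1/2}(a/r).
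\end{equation}

\emph{Proof of \eqref{sa}.} The first bound follows from \eqref{pt}. It gives $\|\tp\|\les a^2\cY$, and the last bound follows since $\|\phi_\la\|\sim\la\ell^{1/2}$. Differentiating \eqref{orth} in time gives $|\dot\la|\les\|\phi_t\|$. Finally $\phi\ge\phi_\la/2$ on $[\la/2,\la]$, so $\la\les\|\phi\|$.

\emph{Proof of \eqref{sb}.} Expand $\cE$ about $\phi_\la$. The tail of $\phi_\la$ outside $B_a$ gives $O(\la^2/a^2)$. The linear term is a boundary term of size $\la|\tp(a)|\les\la b_0+\la^2/a^2$. By \eqref{pt} and Poincar\'e's inequality,
\[
\frac{\la^2}{a^2}+\int_{B_a}\big(|\nabla\tp|^2+\phi_\la^2\tp^2+k_1^2\big)\les a^2\cX^2 .
\]
Using $|\tp-\tp(a)|\le2\epsilon_0/r$, we also get $\int_{B_a}\tp^4\les a^4b_0^4+a^2\cX^2$.

\emph{Proof of \eqref{sd}.} We have
\[
|V\phi-2\phi_\la^3|\les\phi_\la^2|\tp|+|\tp|^3+|k_1\phi|+|k_0\phi| .
\]
Use $\phi_\la^2\les\la r^{-3}$, $|\tp|^3\le\tp^2/r$ and $\|r\phi\|\les\la a+a^3\cY$. By \eqref{sa} and \eqref{pt}, the first three terms have integral $O(\la a\cY+a^3\cY^2)=O(a^3\cY^2)$. The last has integral $O(a^2\|k_0\phi\|)$.

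\emph{Proof of \eqref{se}.} Since $r\Delta\tp=(r\tp_r+2\tp)_r$,
\[
\dot\Lambda=\big[r\tp_r+2\tp\big]_\la^a+\int_\la^a(V\phi-2\phi_\la^3)\,r\,dr+a\dot a\,\phi(a)-\la\dot\la\,\phi(\la).
\]
By \eqref{pt}, the bracket is $2\phi(a)+O(\cX)$. The last term is $O(\cD^{1/2})$. For the integral we use
\begin{gather*}
\int_\la^a\phi_\la^2|\tp|\,r\,dr\les\cX,\qquad \int_0^a|\tp|^3r\,dr\le\int_0^a\tp^2dr\les a\cY^2,\\
\int_0^a|k_1\phi|\,r\,dr\les\|k_1/r\|\Big(\int f^2\frac{dr}r\Big)^{1/2}\les\cD^{1/2}.
\end{gather*}
The term containing $k_0$ is bounded by $2\|k_0\|_\infty\int_0^a|f|\,dr$.
\end{proof}

\end{document}
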